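# Exponential concentration in the Nazarov–Sodin law

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a centred stationary Gaussian function on $\mathbb R^m$, and let $S\ni0$ be a bounded open convex set. Let $N_S(R)$ be the number of connected components of $Z(F)=F^{-1}(0)$ contained in $RS$. Nazarov and Sodin [NS16, Theorem 1] proved that
$$N_S(R)/\operatorname{vol}(RS)\to\nu\quad\text{almost surely and in }L^1$$
for a constant $\nu$. They assume that the spectral measure has a finite fourth moment, has no atoms, and is not supported on a hyperplane. They proved analogous laws on manifolds, with the Kostlan and trigonometric ensembles as their two examples.

These laws come with no rate. In [NS16, §1.6.3], exponential concentration is left open for these models, the obstacle being small components. We prove it for both ensembles and for a large class of stationary fields. We also show that it is false in general, and we locate the threshold.

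### Previous results

* Exponential concentration is known for random Laplace eigenfunctions, which have no small components (Nazarov–Sodin [NS09], Rozenshein [Ro], Priya [Pr]). In dimension one it is known for a class of analytic processes with integrable covariance (Basu–Dembo–Feldheim–Zeitouni [BDFZ]).
* For other fields with $m\ge2$, Rivera–Vanneuville [RV] and Beliaev–Muirhead–Rivera [BMR] bounded the lower tail. For the Bargmann–Fock field the bound is $\exp(-cR^{2m/(m+2)})$. The best two-sided bound I know is McAuley's [Mc]: $O(R^{-p})$ for every $p$, for rapidly decaying covariances, in the plane or under a percolation hypothesis. Hegde [He] obtained volume-order bounds for the probability of having no critical point.
* The number of critical points has finite moments of all orders (Gass–Stecconi [GS], Ancona–Letendre [AL]).
* Kostlan hypersurfaces of degree $n$ with total Betti number of order $n^m$ have probability at most $Ce^{-cn}$ (Diatta–Lerario [DL]; see also Gayet–Welschinger [GW] and Ancona [An]).

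### New results

Let $0<a\le b\le\infty$. Suppose that $F$ has covariance $\int e^{2\pi ix\cdot\lambda}w(\lambda)\,d\lambda$. We write $w\in\mathcal W(a,b)$ if, for some $c,C>0$,
$$c\,e^{-C|\lambda|^b}\le w(\lambda)\le C\,e^{-c|\lambda|^a}.$$
For $a=\infty$ the upper bound means that $w$ is bounded and compactly supported. For $b=\infty$ the lower bound means that $w\ge c$ on some ball. Put $\gamma=1/a-1/b$.

**Theorem 1.** Let $m\ge1$.

(i) If $\gamma<1/m$ and $w\in\mathcal W(a,b)$, then for every $\varepsilon>0$ there are $c,C>0$ such that
$$\mathbb P\Big(\Big|\frac{N_S(R)}{\operatorname{vol}(RS)}-\nu\Big|>\varepsilon\Big)\le Ce^{-cR^m}\qquad(R\ge1).$$

(ii) If $\gamma>1/m$, there is a Schwartz density $w\in\mathcal W(a,b)$ such that, for every $A>0$,
$$\lim_{R\to\infty}R^{-m}\log\mathbb P\big(N_S(R)\ge AR^m\big)=0.$$

Part (i) covers the Bargmann–Fock field. It covers band-limited fields with $w$ the indicator of a ball, annulus or cube, whose covariances are not integrable. It also covers the non-analytic fields with $w=e^{-|\lambda|^a}$, $a<1$. The speed $R^m$ is optimal (§6.2). We do not settle the case $\gamma=1/m$.

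The *Kostlan ensemble* is $f(\omega)=\sum_{|J|=n}\zeta_J\sqrt{n!/J!}\,\omega^J$ on $\mathbb S^m$, with independent standard Gaussians $\zeta_J$. Its scale is $R=\sqrt n$. The *trigonometric ensemble* is the standard Gaussian element, for the $L^2$ norm, of the space of real trigonometric polynomials on $\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$ of degree at most $n$ in each variable. Its scale is $R=n$. Let $N(f)$ be the number of components of $Z(f)$. By [NS16, Theorem 3 and §2], in each ensemble $N(f)/R^m$ converges in $L^1$ to a constant $\nu_*>0$.

**Theorem 2.** In both ensembles, for every $m\ge1$ and $\varepsilon>0$, there are $c,C>0$ such that
$$\mathbb P\big(|N(f)/R^m-\nu_*|>\varepsilon\big)\le Ce^{-cR^m}.$$

Let $\mathrm{Crit}$ denote the number of critical points in $RS$, $\mathbb S^m$ or $\mathbb T^m$, according to the model.

**Theorem 3.** In the settings of Theorems 1(i) and 2, there are $\delta,c,C,t_0>0$ such that, for all $t\ge t_0$ and all large $R$,
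$$\mathbb P(\mathrm{Crit}\ge tR^m)\le C\exp(-c\,t^{1+\delta}R^m).$$
For the Kostlan ensemble one can take any $\delta<2/m$.

In particular, for the fields of Theorem 1(i), the number of critical points in a bounded set has all exponential moments.

**Corollary 4.** For the Kostlan ensemble and $0<\alpha<2^{-m}$,
$$\mathbb P\big(N(f)\ge\alpha n^m\big)=\exp\big(-n^{m+1+o(1)}\big).$$
The upper bound holds for every $\alpha>0$, and also for the total Betti number of $Z(f)$.

### Method

Every small component encloses a critical point. We sort critical points by the size $e^{-s}$ of their Hessian determinant. In Rice's formula each such point gains a factor $e^{-s}$, but the joint density of the gradients may be huge. We show that a large subset of these points admits interpolation by polynomials of degree $o(s)$ and norm $e^{o(s)}$. On that subset the density costs only $e^{o(s)}$ per point.

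The main new tool is the determinant inequality of Lemma 6. It is an analytic analogue of the Macaulay and Lech inequalities for ideals, and it multiplies leading coefficients as in Zaharjuta's theory of Chebyshev constants. The Bezoutian used in Lemma 8 is classical. Interpolation was combined with Rice's formula, for fixed moments, in [GS, AL]. The last step, stability plus Gaussian isoperimetry, follows [NS09].

## 2. A common setting

We label the stationary, Kostlan and trigonometric models (S), (K), (T). We call the random function $f$, normalise it to variance one, and write $\mathcal H$ for its Cameron–Martin space. Put $V=R^m$ and assume that $R$ is large. Constants $c,C$ may depend on the model and on fixed exponents, but not on $R$, $n$ or the parameters $j,M,s$ below.

We work in a cube $\Omega=[-\rho,\rho]^m$, where $\rho\asymp R$ is an integer. Write $u=x/R$.

* **(S)** Put $n=\infty$, and let $\Omega$ contain the $2$-neighbourhood of $RS$.
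* **(K)** Put $a=b=2$, and use the chart $\omega(x)=(1,u)/\sqrt{1+|u|^2}$.
* **(T)** Put $a=b=\infty$, and use the chart $\theta_i(x)=2\arctan u_i$.

In (K) and (T), take $\rho=\lfloor R/(8\sqrt m)\rfloor$. A fixed finite number of isometric copies of the chart cover the manifold, and $f$ has the same law in each.

In all cases $f(x)$ is independent of $\nabla f(x)$ and $\operatorname{Cov}\nabla f(x)\ge cI$. So $(f(x),\nabla f(x))$ has a uniformly bounded density. Almost surely, $0$ is a regular value, all critical points are non-degenerate, and none lies on $\partial\Omega$ [AW, Propositions 6.5 and 6.11].

Put $r_0=1$ and $r_j=\min(j,n)^{1-1/a}$ for $j\ge1$.

**Lemma 5.**

(a) For $h\in\mathcal H$ and $|\alpha|=j$, we have $\|\partial^\alpha h\|_{L^2(\Omega)}\le C^{j+1}j!\,r_j^{-j}\|h\|_{\mathcal H}$.

(b) For each $y\in\Omega$ and integer $2\le M\le n/8$, there is a smooth $\psi$ on $\Omega$ with $\psi(y)=1$ and
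$$|\psi(x)|+|\nabla\psi(x)|\le\big(C_0M^{1-1/b}/|x-y|\big)^{2M}.\tag{1}$$
Moreover, for $|\alpha|\le M$, the function $(x-y)^\alpha\psi(x)$ is the restriction of an element of $\mathcal H$ of norm at most $M^{CM}$.

*Proof of (a).* In (S) we have $\|h\|_{\mathcal H}^2=\int|\hat h|^2/w$. The claim follows from Plancherel's theorem and $\sup|2\pi\lambda|^j\sqrt{w(\lambda)}\le C^{j+1}j^{j/a}$.

In the other two models $h$ extends holomorphically to $\{z\in\mathbb C^m:|z|\le R/4\}$. We claim that
$$\int_{|z|\le R/4}|h(z)|^2e^{-C|\operatorname{Im}z|^\kappa}\,d\mathrm{vol}(z)\le C\|h\|_{\mathcal H}^2,\tag{2}$$
with $\kappa=2$ in (K) and $\kappa=1$ in (T).

In (K), write $h=P(u)(1+u\cdot u)^{-n/2}$, with $u=z/R$ and $\deg P\le n$. Computing on monomials gives
$$\|h\|_{\mathcal H}^2=\frac{(n+m)!}{\pi^mn!}\int_{\mathbb C^m}|P(u)|^2(1+|u|^2)^{-n-m-1}\,d\mathrm{vol}(u).$$
Now (2) follows from $|1+u\cdot u|/(1+|u|^2)\ge1-2|\operatorname{Im}u|^2$.

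In (T), $\|h\|_{\mathcal H}^2$ is $(2n+1)^m$ times the mean of $|h|^2$. Hence
$$\int_{\mathbb T^m}|h(\theta+i\phi)|^2d\theta\le Cn^{-m}e^{2n|\phi|_1}\|h\|_{\mathcal H}^2.$$
Multiply by $e^{-3n|\phi|_1}$, integrate in $\phi$, and change variables to $z$. The Jacobian is comparable to $n^{-2m}$, and $n|\phi|_1\le C|\operatorname{Im}z|$. This gives (2).

Let $r=r_j/(8\sqrt m)$, so that $r\ge c$ and $r^\kappa\le j+1$. The polydisc $\Pi_x$ of radius $r$ about $x\in\Omega$ lies in $\{|z|\le R/4\}$. Orthogonality of monomials gives
$$|\partial^\alpha h(x)|^2\le C^{j+1}j!^2r^{-2j-2m}\int_{\Pi_x}|h|^2.$$
Integrating over $x\in\Omega$ and using (2) proves (a).

*Proof of (b).* **(S)** If $b<\infty$, take $\lambda_0=0$ and $\Lambda=M^{1/b}$. If $b=\infty$, fix $\lambda_0,\Lambda$ with $w\ge c$ on $\pm\lambda_0+[-\Lambda,\Lambda]^m$. With $\operatorname{sinc}t=\sin t/t$, set
$$\psi(x)=\cos\big(2\pi\lambda_0\cdot(x-y)\big)\prod_i\operatorname{sinc}^{2M+1}\big(\Lambda(x_i-y_i)/M\big).$$
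Then (1) follows from $|\operatorname{sinc}t|\le\min(1,1/|t|)$. The same bound shows that $(x-y)^\alpha\psi$ has $L^2(\mathbb R^m)$ norm at most $M^{CM}$. Its spectrum lies in $\pm\lambda_0+[-\Lambda,\Lambda]^m$, where $w\ge e^{-CM}$. This gives the bound in $\mathcal H$.

**(K)** Put $v=y/R$ and
$$\psi(x)=\big(\omega_0(x)/\omega_0(y)\big)^M\langle\omega(x),\omega(y)\rangle^{n-M}.$$
Since $|\omega(x)-\omega(y)|\asymp|x-y|/\sqrt n$, we have
$$|\psi|+|\nabla\psi|\le C^Me^{-c|x-y|^2}\le C^MM!\,(c|x-y|^2)^{-M},$$
which gives (1).

Choose orthonormal coordinates $\xi_0,\dots,\xi_m$ with $\xi_0=\langle\omega,\omega(y)\rangle$. Then $(x-y)^\alpha\psi$ equals $\omega_0(y)^{-M}\xi_0^{n-M}$ times $M$ factors, each of the form $\omega_0$ or $R(\omega_i-v_i\omega_0)$. Each factor is a linear form in $\xi_0,R\xi_1,\dots,R\xi_m$ with bounded coefficients. The norm of $\mathcal H$ is rotation invariant. For $|\mu|\le M$, the monomial $\xi_0^{n-|\mu|}\prod_i(R\xi_i)^{\mu_i}$ therefore has squared norm
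$$n^{|\mu|}\mu!\,(n-|\mu|)!/n!\le2^MM!.$$
The norm bound follows.

**(T)** Let $\mathcal D$ be the Dirichlet kernel of degree $\lfloor n/(6M)\rfloor$, normalised by $\mathcal D(0)=1$. Put $v=y/R$ and
$$\psi(x)=\prod_i\Big(\frac{1+v_i^2}{1+u_i^2}\Big)^M\mathcal D\big(\theta_i(x)-\theta_i(y)\big)^{2M+1}.$$
For $|t|\le\pi$ we have $|\mathcal D(t)|\le\min(1,CM/(n|t|))$ and $|\mathcal D'(t)|\le n$. This gives (1).

The $i$-th factor of $(x-y)^\alpha\psi$ is a trigonometric polynomial in $\theta_i$ of degree at most $M+n/2\le n$. Writing $t=\theta_i-\theta_i(y)\in[-\pi,\pi]$, it is bounded by
$$C^M|nt|^{\alpha_i}\min(1,CM/|nt|)^{2M+1}.$$
Squaring and integrating gives the norm bound. ∎

A *unit cube* will mean a closed cube of the lattice $\mathbb Z^m$ contained in $\Omega$. For a large constant $C_1$ and a unit cube $Q$, define
$$A_Q(g)=\sup_\alpha\frac{\sup_Q|\partial^\alpha g|}{C_1^{|\alpha|}\,|\alpha|!\;r_{|\alpha|}^{-|\alpha|}},\qquad [g]^2=\sum_QA_Q(g)^2.$$
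Increasing $j$ by a bounded amount multiplies $j!\,r_j^{-j}$ by at most $C^{j+1}$. So Lemma 5(a) and the Sobolev inequality give
$$\sum_Q\sup_Q|\partial^\alpha h|^2\le(C^{j+1}j!\,r_j^{-j})^2\|h\|_{\mathcal H}^2,\qquad j=|\alpha|.$$
In particular $\operatorname{Var}\partial^\alpha f(x)\le(C^{j+1}j!\,r_j^{-j})^2$. The Sobolev inequality then bounds $\mathbb E\sup_Q|\partial^\alpha f|^2$ in the same way. Summing over $\alpha$, with $C_1$ large, we get
$$[h]\le C\|h\|_{\mathcal H},\qquad\mathbb EA_Q(f)^2\le C.\tag{3}$$
Gaussian concentration for the seminorm $[\,\cdot\,]$ now gives
$$\mathbb P([f]^2\ge t)\le e^{-ct}\qquad(t\ge CV).\tag{4}$$

## 3. Cheap interpolation on a large subset

Let $\|p\|_2$ be the Euclidean norm of the coefficients of a polynomial $p$. It equals the $L^2$ norm of $p$ for the Haar probability measure on the torus $\{|z_1|=\dots=|z_m|=1\}$.

Call a finite set $X\subset[-1,1]^m$ **$(D,H)$-interpolating** if there are real polynomials $p_x$, $x\in X$, with
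$$\deg p_x\le D,\qquad\|p_x\|_2\le H,\qquad p_x(y)=\delta_{xy}\quad(x,y\in X).$$
Such a set has at most $(D+1)^m$ points.

For a finite $X\subset[-1,1]^m$ and $T>0$, let $E_d$ be the matrix $(x^\alpha)_{x\in X,\,|\alpha|\le d}$, and put
$$\Delta(d,T)=\log\det(I+T\,E_d^{\mathsf T}E_d).$$

**Lemma 6.** For all integers $D,L\ge1$,
$$\Delta(D,T^L)\le L^{m+1}\big(1+\log(D+1)\big)^m\,\Delta(\lfloor D/L\rfloor,T).$$

*Proof.* Put $d=\lfloor D/L\rfloor$ and $\|p\|_T^2=\|p\|_2^2+T\sum_{x\in X}p(x)^2$. Then $I+TE_d^{\mathsf T}E_d$ is the Gram matrix of the monomials for this norm. Order monomials by degree and then lexicographically. Gram–Schmidt orthogonalisation gives
$$\Delta(D,T^L)=\sum_{|\mu|\le D}U(\mu),\qquad U(\mu)=\log\min\{\|p\|_{T^L}^2:\ p=x^\mu+\text{lower terms}\}.$$

Fix $\mu$, and let $\Gamma=\{\alpha:0\le\alpha_i\le\lfloor\mu_i/L\rfloor\text{ for all }i\}$. Its elements have degree at most $d$, and $|\Gamma|\ge L^{-m}\prod_i(\mu_i+1)$. Orthonormalise the monomials indexed by $\Gamma$ with respect to $\|\cdot\|_T$. This gives polynomials $e_\alpha=\kappa_\alpha x^\alpha+\text{lower terms}$, with $\kappa_\alpha>0$. A principal minor of a symmetric matrix $\ge I$ is at most its determinant, so
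$$-2\sum_{\alpha\in\Gamma}\log\kappa_\alpha\le\Delta(d,T).\tag{5}$$

Let $B(z)=|\Gamma|^{-1}\sum_{\alpha\in\Gamma}|e_\alpha(z)|^2$. The sum here is the squared norm of evaluation at $z$ on the complex span of the $e_\alpha$. On the torus, every $p$ in this span satisfies $|p(z)|^2\le|\Gamma|\,\|p\|_2^2$. On $X$ it satisfies $T|p(x)|^2\le\|p\|_T^2$. Hence $B\le1$ on the torus and $TB\le1$ on $X$. By orthonormality, $\int B+\sum_XTB=1$, where the integral is over the torus.

Choose $\alpha^1,\dots,\alpha^L$ independently and uniformly in $\Gamma$, and put
$$p=x^{\mu-\alpha^1-\dots-\alpha^L}\,e_{\alpha^1}\cdots e_{\alpha^L}.$$
This is a polynomial with leading term $\big(\prod_l\kappa_{\alpha^l}\big)x^\mu$. Therefore
$$U(\mu)\le\log\|p\|_{T^L}^2-2\sum_l\log\kappa_{\alpha^l}.\tag{6}$$
Monomials are bounded by $1$ on the torus and on $X$. By independence,
$$\mathbb E\|p\|_{T^L}^2\le\int B^L+\sum_X(TB)^L\le1.$$
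Take expectations in (6), and use Jensen's inequality and (5):
$$U(\mu)\le\frac{L\,\Delta(d,T)}{|\Gamma|}\le\frac{L^{m+1}\Delta(d,T)}{\prod_i(\mu_i+1)}.$$
Summing over $\mu$ proves the lemma. ∎

**Lemma 7.** Let $D\ge2$ and $L\ge1$ be integers, and let $H^{1/L}\ge(D+1)^m$. Every $(D,H)$-interpolating set $X$ contains a $(\lfloor D/L\rfloor,H^{3/L})$-interpolating set $Y$ with
$$|Y|\ge c_m|X|/(L\log D)^m.$$

*Proof.* Assume $X\neq\emptyset$. Put $d=\lfloor D/L\rfloor$, $J=H^{1/L}\ge3$ and $T=J^4$. Since $|X|\le J\le H$, the matrix $E_D$ has a right inverse of norm at most $H^{3/2}$. Thus its $|X|$ singular values are at least $H^{-3/2}$, and
$$\Delta(D,T^L)\ge|X|\log H=|X|\,L\log J.\tag{7}$$

Let $v_x$ be the rows of $E_d$. Choose $Y\subset X$ to maximise $J^{5|Y|}\det\operatorname{Gram}(v_y)_{y\in Y}$. It is nonempty because $|v_x|\ge1$.

Removing a point cannot increase this quantity. So each $v_y$, $y\in Y$, is at distance at least $J^{-5/2}$ from the span of the others. The dual basis therefore consists of vectors of norm at most $J^{5/2}$. These vectors are the coefficients of the required polynomials.

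Adding a point cannot increase the quantity either. So every $v_x$ is within $J^{-5/2}$ of the span of $(v_y)_{y\in Y}$. The singular values $\sigma_1\ge\sigma_2\ge\dots$ of $E_d$ thus satisfy
$$\sum_{i>|Y|}\sigma_i^2\le|X|J^{-5}\le1/T.$$
Also $\sigma_1^2\le|X|(d+1)^m\le J^2$. Hence
$$\Delta(d,T)\le|Y|\log(1+J^6)+1\le8|Y|\log J.$$
Combine this with (7) and Lemma 6. ∎

## 4. Nearly degenerate critical points

In §§4–5 we assume $\gamma<1/m$; note that $\gamma=0$ in (K) and (T). Fix $\beta\in(m\gamma,1)$. The parameter $s$ runs over $s_0,2s_0,4s_0,\dots$, where $s_0$ is a sufficiently large integer independent of $R$.

Call a critical point $x\in\Omega$ **$s$-regular** if

* $|\det\nabla^2f(x)|\ge e^{-s}$, and
* $A_Q(f)\le e^s$ for every unit cube $Q$ within distance $s$ of $x$.

The **level** of $x$ is the least $s$ for which it is $s$-regular. Almost surely every critical point has a finite level.

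Divide $\Omega$ into equal cubes of half-side $\ell$, called *$s$-cells*, as follows. If $s>n$, take $\ell=\rho$. If $s\le n$, take the largest $\ell\le c_1r_s$ for which $\rho/\ell$ is an integer. Here $c_1\le1/(2\sqrt m)$ is a small constant fixed in the next proof. Cells have diameter at most $s$, and $\ell\ge s^{-C}$. If there is more than one cell, then $\ell\ge c_1r_s/2$.

**Lemma 8.** There is an integer constant $C_2\ge2$ with the following property. The set $X$ of $s$-regular critical points in an $s$-cell, after the cell is rescaled to $[-1,1]^m$, is $(D,e^{C_2s})$-interpolating, where $D=C_2\min(s,n)$. In particular $|X|\le(D+1)^m$.

*Proof.* Assume $X\ne\emptyset$. Then $A_Q(f)\le e^s$ for all $Q$ meeting the cell.

Let $G:[-1,1]^m\to\mathbb R^m$ be a smooth map that vanishes on $X$ and has invertible derivative $G'$ there. For $\zeta\in X$ define
$$\Phi_\zeta(\xi)=\frac1{\det G'(\zeta)}\det\int_0^1G'\big(\zeta+t(\xi-\zeta)\big)\,dt.\tag{8}$$
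The integrated matrix sends $\xi-\zeta$ to $G(\xi)-G(\zeta)$. Hence $\Phi_\zeta(\xi)=\delta_{\zeta\xi}$ for $\xi\in X$. We also use the bound
$$\|p\|_2\le C^{\deg p}\sup_{[-1,1]^m}|p|,\tag{9}$$
which follows by expanding $p$ in products of Chebyshev polynomials.

*Case $s>n$.* Put $W=(1+|u|^2)^{n/2+1}$ in (K) and $W=\prod_i(1+u_i^2)^{n+1}$ in (T). Then $G(\xi)=(W\nabla f)(\rho\xi)$ is a polynomial map of degree at most $Cn$, bounded by $e^{Cs}$ on the cube. On $X$ we have $|\det G'|\ge e^{-s}$. By (8) and (9), the $\Phi_\zeta$ are polynomials of degree at most $Cn$ and norm at most $e^{Cs}$.

*Case $s\le n$.* Let $z$ be the centre of the cell, and put $G(\xi)=\nabla f(z+\ell\xi)$. The entries of $G'$ are bounded by $e^{2s}$, and $|\det G'|\ge e^{-2s}$ on $X$.

Put $j=(2m+4)s$, so that $r_j\ge cr_s$. By the definition of $A_Q$, each entry of $G'$ differs from its Taylor polynomial of degree $j-1$ at $0$ by at most
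$$\ell\,\frac{(m\ell)^j}{j!}\,e^sC_1^{j+2}(j+2)!\,r_{j+2}^{-j-2}\le\ell e^s(C\ell/r_s)^j\le e^{-(2m+2)s},$$
provided $c_1$ is small enough.

Replace $G'$ by this Taylor polynomial inside the integral in (8). We obtain polynomials $\tilde\Phi_\zeta$ of degree at most $mj$ with $|\tilde\Phi_\zeta-\Phi_\zeta|\le e^{-s}$ on the cube. By (9) their norms are at most $e^{Cs}$.

If $X'\subset X$ has at most $(mj+1)^m+1$ points, the matrix $(\tilde\Phi_\zeta(\xi))_{\zeta,\xi\in X'}$ is within $1/2$ of the identity in operator norm. So the $\tilde\Phi_\zeta$, $\zeta\in X'$, are linearly independent. This forces $|X|\le(mj+1)^m$. We may therefore take $X'=X$, and inverting the matrix gives exact interpolation polynomials. ∎

For points $y_1,\dots,y_k\in\Omega$, define the deterministic quantity
$$\Theta(y_1,\dots,y_k)=\det\operatorname{Cov}\big(\nabla f(y_1),\dots,\nabla f(y_k)\big).$$

**Lemma 9.** Every set $X$ of $s$-regular critical points contains a set $Y$ with $|Y|\ge s^{-\beta}|X|$ such that
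$$\Theta(y_1,\dots,y_k)>e^{-sk/2}$$
for all $k\ge1$ and all distinct $y_1,\dots,y_k\in Y$.

*Proof.* Fix $\eta\in(0,1/4)$ with $m(\gamma+\eta/b+2\eta)<\beta$. Put $L=\lceil s^{2\eta}\rceil$ and $d=2\lfloor D/L\rfloor+1$. Take $M=\lceil s^{1-\eta}\rceil$ if $s\le n$, and $M=d+1$ if $s>n$. In both cases $d\le M\le n/8$ and $M\le Cs^{1-\eta}$. Put $K=3C_0M^{1-1/b}$.

*Selecting the points.* If there is more than one cell, then $s\le n$, and
$$P:=1+\lceil K/\ell\rceil\le Cs^{\gamma+\eta/b}.$$
In that case index the cells by points of $\mathbb Z^m$. Keep only the cells in one residue class modulo $P$, chosen to contain at least $P^{-m}|X|$ points of $X$. Retained cells whose indices differ by $Pj$ are at distance at least $K|j|_\infty$.

In each retained cell, apply Lemmas 8 and 7 to the points of $X$. Let $Y$ be the union of the resulting subsets. By the choice of $\eta$, we have $|Y|\ge s^{-\beta}|X|$.

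*Test functions.* Let $y\in Y$ lie in the cell with centre $z$. Let $p_y$ be its interpolation polynomial from Lemma 7, and let $\psi_y$ be given by Lemma 5(b). For $1\le i\le m$, put
$$h_{y,i}(x)=p_y\big((x-z)/\ell\big)^2\,(x_i-y_i)\,\psi_y(x).$$
If $y'\in Y$ lies in the same cell, then
$$\partial_{i'}h_{y,i}(y')=\delta_{yy'}\delta_{ii'}.\tag{10}$$

The polynomial factor of $h_{y,i}$ has degree at most $d\le Cs^{1-2\eta}$. Expand it in powers of $x-y$. Since $\|p_y\|_2\le\exp(Cs^{1-2\eta})$ and $\ell\ge s^{-C}$, the absolute values of the coefficients sum to at most $\exp(Cs^{1-2\eta}\log s)$. By Lemma 5(b), $h_{y,i}$ extends to an element of $\mathcal H$ with
$$\|h_{y,i}\|_{\mathcal H}\le\exp(Cs^{1-\eta}\log s).\tag{11}$$

If there is more than one cell, then $s^{1-2\eta}\log s=o(M)$ as $s\to\infty$. For $t=|x-y|\ge K$, (1) then gives
$$|\nabla h_{y,i}(x)|\le e^{o(M)}(1+K)^d\,9^{-M}(K/t)^{2M-d}\le e^{-M}(K/t)^{m+1}.$$
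Summing over the points $y'\in Y$ in other cells, we get
$$\sum_{y',i'}|\partial_{i'}h_{y,i}(y')|\le m(D+1)^me^{-M}\sum_{j\in\mathbb Z^m\setminus0}|j|_\infty^{-m-1}\le\tfrac12.\tag{12}$$

*The determinant.* Consider the $mk\times mk$ matrix $A=(\partial_{i'}h_{y,i}(y'))$, with $y,y'\in\{y_1,\dots,y_k\}$. By (10) and (12), its eigenvalues lie within $1/2$ of $1$. So $|\det A|\ge2^{-mk}$.

The functionals $h\mapsto\partial_{i'}h(y')$ are represented by vectors of $\mathcal H$ whose Gram determinant is $\Theta(y_1,\dots,y_k)$. The Cauchy–Schwarz inequality in the exterior power of $\mathcal H$ and Hadamard's inequality give
$$4^{-mk}\le(\det A)^2\le\Theta(y_1,\dots,y_k)\prod_{y,i}\|h_{y,i}\|_{\mathcal H}^2.$$
Together with (11), this proves the claim for $s_0$ large. ∎

Let $\mathcal N_s$ be the number of critical points in $\Omega$ of level $s$, and put $\mathcal N_{>s}=\sum_{s'>s}\mathcal N_{s'}$.

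**Proposition 10.** For $v\ge V/s$,
$$\mathbb P(\mathcal N_{>s}\ge v)\le C\exp(-c\,v\,s^{1-\beta}).$$

*Proof.* We first show that, for $s>s_0$ and $v\ge V/s^2$,
$$\mathbb P(\mathcal N_s\ge v)\le2\exp(-c\,v\,s^{1-\beta}).\tag{13}$$
A point of level $s$ is $s$-regular but not $(s/2)$-regular. So if $\mathcal N_s\ge v$, one of the following two events occurs.

*Event 1: at least $v/2$ of the $s$-regular points have $|\det\nabla^2f|<e^{-s/2}$.*

Put $k=\lceil s^{-\beta}v/2\rceil$. Let $\mathcal O\subset(\operatorname{int}\Omega)^k$ be the deterministic open set where $\Theta>e^{-sk/2}$. By Lemma 9, the Gaussian field
$$(y_1,\dots,y_k)\mapsto(\nabla f(y_1),\dots,\nabla f(y_k))$$
has at least $k!$ zeros in $\mathcal O$ at which its Jacobian is less than $e^{-sk/2}$ in absolute value.

On $\mathcal O$ the density of this field at $0$ is at most $e^{sk/4}$. By Rice's formula with weights [AW, Theorems 6.2 and 6.4], the expected number of such zeros is at most $(\operatorname{vol}\Omega)^ke^{-sk/2}e^{sk/4}$. So Event 1 has probability at most
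$$\frac{(CVe^{-s/4})^k}{k!}\le(Cs^3e^{-s/4})^k\le e^{-sk/8}.$$

*Event 2: at least $v/2$ of the $s$-regular points lie within distance $s/2$ of a unit cube with $A_Q(f)>e^{s/2}$.*

There are at most $e^{-s}[f]^2$ such cubes. By Lemma 8, each accounts for at most $s^C$ of these points. Hence $[f]^2\ge ve^{s/2}$. By (4), this has probability at most $\exp(-cve^{s/2})$.

This proves (13). For $j\ge1$, put $s_j=2^js$ and $v_j=c'v\,2^{-j(1-\beta)/2}$, with $c'$ chosen so that $\sum v_j=v$. Then $v_j\ge V/s_j^2$, and (13) gives
$$\mathbb P(\mathcal N_{>s}\ge v)\le\sum_{j\ge1}2\exp\big(-c\,v\,s^{1-\beta}2^{j(1-\beta)/2}\big).$$
This yields the claim when $vs^{1-\beta}\ge1$. Otherwise the claim is trivial. ∎

**Proof of Theorem 3.** There are at most $C(1+V/r_s^m)$ $s$-cells. By Lemma 8, the number of critical points of level at most $s$ is therefore at most $C_3Vs^p$, with $p=m\max(1,1/a)$. In (K) we have $r_s\le R$, so we may take $p=m/2$.

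Given a large $t$, choose the largest $s$ with $C_3s^p\le t/2$. Apply Proposition 10 with $v=tV/2$. The probability of at least $tV$ critical points in $\Omega$ is then at most
$$C\exp\big(-c\,t^{1+(1-\beta)/p}\,V\big).$$
Take a union bound over the charts. In (K), $\beta>0$ can be arbitrarily small. ∎

## 5. Proof of Theorems 1(i) and 2

The *window* is $RS$, $\mathbb S^m$ or $\mathbb T^m$. Let $N(g)$ be the number of components of $Z(g)$ contained in it. In (S), put $\nu_*=\nu\operatorname{vol}S$. By [NS16], $N(f)/V\to\nu_*$ in probability. From now on unit cubes may belong to any of the finitely many charts. Fix $\varepsilon>0$.

**Step 1: small sets carry few critical points.** Call $g$ *spread* if $0$ is a regular value of $g$ and every union of at most $3\vartheta V$ unit cubes contains at most $\varepsilon V$ critical points of $g$.

By Proposition 10, we can fix $s$ so that, with probability at least $1-Ce^{-V}$, the charts contain at most $\varepsilon V/2$ critical points of level greater than $s$ in total. By Lemma 8, a unit cube contains at most $s^C$ critical points of level at most $s$. So, for $\vartheta=\vartheta(\varepsilon)>0$ small enough,
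$$\mathbb P(f\text{ is not spread})\le Ce^{-V}.\tag{14}$$

**Step 2: local counts.** For a closed ball $B$, let $N^-(B;g)$ be the number of components of $Z(g)$ contained in the interior of $B$. Let $N^+(B;g)$ be the number of components of $B\setminus Z(g)$. Suppose that $0$ is a regular value of $g$.

For $m\ge2$, taking outer boundaries gives a bijection between the nodal domains compactly contained in an open convex set and the compact components of $Z(g)$ contained in it. Hence $N^+-N^-$ is non-negative and is at most the number of components of $\partial B\setminus Z(g)$.

Let $B$ have radius $r>1$, with its $2$-neighbourhood in $\Omega$. By [NS16, Lemma 9], the expected number of components of $\partial B\setminus Z(f)$ is at most $Cr^{m-1}$. That lemma requires variance one, uniformly bounded variances of the derivatives up to order two, and a uniformly non-degenerate gradient, all of which hold here. Thus
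$$\mathbb E\big(N^+(B;f)-N^-(B;f)\big)\le Cr^{m-1}.\tag{15}$$
For $m=1$ the difference equals $1$, so (15) holds as well.

For any family $\mathcal G$ of disjoint balls in the window,
$$\sum_{B\in\mathcal G}N^-(B;g)\le N(g)\le\sum_{B\in\mathcal G}N^+(B;g)+\mathrm{Crit}_{\mathcal G}(g)+m.\tag{16}$$
Here $\mathrm{Crit}_{\mathcal G}(g)$ counts the critical points in the window outside these balls.

Only the upper bound needs proof. First, $N(g)$ exceeds the number of nodal domains compactly contained in the window by at most $m$. In (S) this follows from the bijection above, and it is immediate for $m=1$. On the manifolds, consider the connected graph whose vertices are the nodal domains and whose edges are the components of $Z(g)$. Its first Betti number is at most that of the manifold, hence at most $m$, which gives the claim. Second, each such nodal domain contains an extremum. So it either meets a ball of $\mathcal G$ or contributes to $\mathrm{Crit}_{\mathcal G}(g)$.

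**Step 3: packing by balls.** In (S) the window is the single piece $RS$. In (K) and (T), divide the manifold into finitely many fixed disjoint open pieces whose closures cover it. We can arrange that each piece has the form $RS_i$ in one chart, that $\partial S_i$ has measure zero, and that the $2$-neighbourhood of $RS_i$ lies in $\Omega$.

Given $R_0$, there is $R_1$ with the following property. For large $R$, the pieces contain a family $\mathcal B$ of disjoint closed balls with radii in $[R_0,R_1]$, and the rest of the window is covered by at most $\vartheta V$ unit cubes. To see this, fill almost all of a cube with finitely many disjoint balls, dilate by a large fixed factor, and repeat periodically.

By (15), we can choose $R_0$ so that, with probability at least $0.9$,
$$\sum_{B\in\mathcal B}\big(N^+(B;f)-N^-(B;f)\big)\le\varepsilon V.\tag{17}$$

**Step 4: most balls are stable.** Let $\Sigma_B\subset C^1(B)$ consist of the functions $g$ for which $0$ is a critical value of $g$ or of $g|_{\partial B}$. For $m=1$ the latter means that $g$ vanishes at an endpoint. By the implicit function theorem, $N^\pm(B;\cdot)$ are locally constant outside $\Sigma_B$.

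Call $B$ *stable* for $f$ if $\operatorname{dist}_{C^1(B)}(f,\Sigma_B)>\delta$. In that case $N^\pm(B;g)=N^\pm(B;f)$ whenever $\|g-f\|_{C^1(B)}\le\delta$, because the segment from $f$ to $g$ avoids $\Sigma_B$.

Suppose that $B$ is not stable and $\|f\|_{C^2(B)}\le A$, with $A\ge1$. Then either $|f|+|\nabla f|\le CA\delta$ on a subset of $B$ of volume at least $c\delta^m$, or $|f|+|\nabla_{\partial B}f|\le CA\delta$ on a subset of $\partial B$ of area at least $c\delta^{m-1}$. The density bound for $(f,\nabla f)$, Markov's inequality and (3) give
$$\mathbb P(B\text{ is not stable})\le C(R_1)\big(A^{m+1}\delta+A^{-2}\big).$$
Choose $A$ large and then $\delta$ small. Then, with probability at least $0.9$,
$$\text{the unstable balls are covered by at most }\vartheta V\text{ unit cubes.}\tag{18}$$

**Step 5: isoperimetry.** Let $\mathcal A$ be the set of spread functions $f$ that satisfy (17), (18) and $|N(f)-\nu_*V|\le\varepsilon V$. For large $R$, it has probability at least $1/2$.

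Let $f_0\in\mathcal A$, and let $g$ be a spread function with $\|g-f_0\|_{\mathcal H}\le\tau\sqrt V$. By (3), the balls of $\mathcal B$ on which $\|g-f_0\|_{C^1}>\delta$ are covered by at most $C(R_1)\tau^2\delta^{-2}V$ unit cubes. Fix $\tau>0$ so that this number is at most $\vartheta V$.

Let $\mathcal G$ consist of the balls that are stable for $f_0$ and on which $\|g-f_0\|_{C^1}\le\delta$. On these balls the local counts of $g$ and $f_0$ agree. The rest of the window is covered by at most $3\vartheta V$ unit cubes, and both functions are spread. So (16) and (17) show that $N(g)$ and $N(f_0)$ both lie in the interval
$$\sum_{B\in\mathcal G}N^-(B;f_0)+[0,\;2\varepsilon V+m].$$
Hence $|N(g)-\nu_*V|\le3\varepsilon V+m$.

By Borell's isoperimetric inequality [Bo, §4.3], the functions that are not within $\mathcal H$-distance $\tau\sqrt V$ of an element of $\mathcal A$ have outer probability at most $e^{-\tau^2V/2}$. With (14), this gives
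$$\mathbb P\big(|N(f)-\nu_*V|>4\varepsilon V\big)\le e^{-\tau^2V/2}+Ce^{-V}$$
for large $R$. Bounded values of $R$ are absorbed in the constant. ∎

## 6. Sharpness

### 6.1 Proof of Theorem 1(ii)

The idea is to suppress the low frequencies on a small fraction of the window, so that a weak high-frequency part creates many components there.

Let $\varphi\ge0$ be smooth, even, and positive exactly on the open unit ball. Put $w_0=\exp(-(1+|\lambda|^2)^{b/2})$ if $b<\infty$, and $w_0=\varphi$ if $b=\infty$. Let $\Lambda_1=1$ and $\Lambda_{k+1}=e^{\Lambda_k}$. Define
$$w=w_0+\sum_{k\ge1}w_k,\qquad w_k(\lambda)=e^{-\Lambda_k^a}\varphi(\lambda/\Lambda_k).$$
Then $w$ is a Schwartz function in $\mathcal W(a,b)$.

Fix $A>0$ and a large $k$. Put $s=\Lambda_k^a$ and $\Lambda=\max(\Lambda_{k-1},(4s)^{1/b})$. Write $F=G+F_k+E$ as a sum of independent stationary fields with respective spectral densities
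$$w_0\mathbf 1_{|\lambda|\le\Lambda}+\sum_{1\le j<k}w_j,\qquad w_k,\qquad w_0\mathbf 1_{|\lambda|>\Lambda}+\sum_{j>k}w_j.$$
The integral of the last density against $(1+|\lambda|)^{2m}$ is at most $Ce^{-2s}$. By the Sobolev inequality, $\mathbb E\sup_B|E|^2\le Ce^{-2s}$ for every ball $B$ of radius at most one.

The field $F_k$ has the law of $\sigma\Phi(\Lambda_k\,\cdot)$, where $\Phi$ has spectral density $\varphi$ and $\sigma=e^{-s/2}\Lambda_k^{m/2}$. The Fourier transform of the uniform measure on $\{|\lambda|=1/2\}$ is radial, positive at $0$, and negative somewhere. By [NS16, Lemma 11], $\Phi$ approximates any multiple of it, uniformly on any ball, with positive probability. So there are $r,p>0$ with
$$\mathbb P\big(\Phi(0)>3,\ \Phi<-3\text{ on }\{|x|=r\}\big)=p.$$

Call a ball of radius $r/\Lambda_k$ *marked* if $F_k+E>2\sigma$ at its centre and $F_k+E<-2\sigma$ on its boundary. For large $k$, each such ball is marked with probability at least $p/2$.

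Let $U$ be the cube centred at $0$ of volume $C'A\Lambda_k^{-m}R^m$, where $C'$ is a large constant. For large $k$ we have $U\subset RS$. For large $R$, the cube $U$ contains at least $4AR^m/p$ disjoint balls of radius $r/\Lambda_k$. The marked fraction of these balls has mean at least $p/2$. So, with probability at least $p/4$, at least $AR^m$ of them are marked.

If also $\sup_U|G|\le e^{-s/2}$, then each marked ball contains a component of $Z(F)$. By independence,
$$\mathbb P(N_S(R)\ge AR^m)\ge\frac p4\,\mathbb P\Big(\sup_U|G|\le e^{-s/2}\Big).$$

The field $G$ has variance at most $C$ and spectrum in $\{|\lambda|\le\Lambda\}$. Fix a Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-\frac14,\frac14]^m$ and is supported in $(-\frac12,\frac12)^m$. The sampling formula reads
$$G(x)=\sum_{j\in\mathbb Z^m}G\big(j/(4\Lambda)\big)\,\chi(4\Lambda x-j).$$
So $\sup_U|G|\le e^{-s/2}$ holds if, for a small constant $c$ and all $j$,
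$$|G(j/(4\Lambda))|\le c\,e^{-s/2}\big(1+\operatorname{dist}(j,4\Lambda U)\big).$$
By Šidák's inequality [Si], the probability of all these events is at least the product of their probabilities. Each $j\in4\Lambda U$ contributes a factor of at least $e^{-Cs}$. By the Gaussian tail bound, the remaining $j$ together contribute at least $\exp(-C_{k,A}R^{m-1})$. Hence
$$\liminf_{R\to\infty}R^{-m}\log\mathbb P(N_S(R)\ge AR^m)\ge-CAs\,(\Lambda/\Lambda_k)^m=-A\,s^{1-m\gamma+o(1)}.$$
Since $m\gamma>1$, the right side tends to $0$ as $k\to\infty$. ∎

### 6.2 The speed in Theorem 1(i) is optimal

Suppose in addition that $w\ge c$ near $0$. We show that, for every $\varepsilon>0$ and all large $R$,
$$\mathbb P(N_S(R)\le\varepsilon R^m)\ge e^{-C_\varepsilon R^m}.$$
Here $\nu>0$ by [NS16, Theorem 1 and Appendix C], so this is a deviation event for small $\varepsilon$.

Normalise $F$ to variance one. Take a real Schwartz function $\chi$ with compact spectrum and $\chi\ge1$ on $S$. Put $h=t\chi(\cdot/R)$ and $g=F+h$. Then $\|h\|_{\mathcal H}^2\le Ct^2R^m$ and $\|h\|_{C^2}\le Ct$.

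On each compact component of $Z(g)$, a point where $x_1$ is maximal is a zero of $(g,\partial_2g,\dots,\partial_mg)$. By Rice's formula, the expected number of these zeros in $RS$ is at most $C(1+t)^me^{-t^2/2}R^m$. For a large fixed $t$, the function $g$ therefore has at most $\varepsilon R^m$ components in $RS$ with probability at least $1/2$. The Cameron–Martin formula and the Cauchy–Schwarz inequality give
$$\mathbb P(N_S(R)\le\varepsilon R^m)\ge\tfrac14e^{-\|h\|_{\mathcal H}^2}.\qquad∎$$

### 6.3 Proof of Corollary 4

Apply the Morse inequalities to $\{f\ge0\}$ and $\{f\le0\}$, and then the Mayer–Vietoris sequence. This shows that the total Betti number of $Z(f)$ is at most $\mathrm{Crit}+2$. Theorem 3 with $t=\frac\alpha2n^{m/2}$ then gives the upper bound $C\exp(-cn^{m+m\delta/2})$ for every $\delta<2/m$.

For the lower bound, let $T_n$ be the Chebyshev polynomial, and put
$$P_0(u)=\sum_{i=1}^mT_n(u_i)-m+1.$$
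There are $\lfloor(n-1)/2\rfloor^m$ boxes in $[-1,1]^m$, with disjoint interiors, such that $P_0\le-1$ on the boundary of each and $P_0=1$ at an interior point. So, for large $n$, every polynomial within $1/2$ of $P_0$ on $[-1,1]^m$ has at least $\alpha n^m$ nodal components.

For a large constant $C$, the coordinates of $e^{-Cn}P_0$ in the dehomogenised Kostlan basis lie in $[-1,1]$. The basis functions are bounded by $(m+1)^{n/2}$ on the cube. Thus $N(f)\ge\alpha n^m$ whenever every $\zeta_J$ is within $e^{-C'n}$ of the corresponding coordinate, for a larger constant $C'$. There are $O(n^m)$ coefficients, so this event has probability at least $\exp(-C''n^{m+1})$. ∎
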